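# Hypergraph isomorphism in time quasipolynomial in the vertices and polynomial in the edges

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that hypergraphs with $n$ vertices and $m$ hyperedges can be canonized, and hence tested for isomorphism, in time $2^{\operatorname{polylog} n}m^{O(1)}$. This answers an open question recorded by Grohe and Neuen. The bound extends to the multiple-coset problem and to all hereditarily finite objects. As an application, isomorphism of $n$-vertex graphs of treewidth $k$ is decidable in time $2^{\operatorname{polylog} k}n^{O(1)}$. The recursion in the proof resembles the refine/flip/split/individualize trees that Kiefer and Neuen introduced to bound the Weisfeiler–Leman dimension.

## 1. Introduction

Babai [1] proved that graph isomorphism is decidable in quasipolynomial time. A hypergraph can have exponentially many hyperedges, so this leaves the following question open (Grohe and Neuen [9, Section 6]; see also Babai [2]).

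> Can isomorphism of hypergraphs with $n$ vertices and $m$ hyperedges be tested in time $n^{\operatorname{polylog} n}m^{O(1)}$?

### Previous results

The best general bounds are $2^{O(n)}$, due to Luks [18], and $(n+m)^{\operatorname{polylog} n}$, due independently to Neuen [20] and Wiebking [24]. Together they do not give even $2^{o(n)}m^{O(1)}$. The recent graph isomorphism preprint [11], applied to incidence graphs, gives $(n+m)^{O(\log(n+m))}$.

Wiebking [24] obtained the desired bound for relations, whose tuples are ordered. He also solved the more general multiple-coset problem, for $m$ cosets on $n$ points, in time $(n+m)^{\operatorname{polylog} n}$.

For graphs of treewidth $k$, Lokshtanov, Pilipczuk, Pilipczuk and Saurabh [16] proved that isomorphism is fixed-parameter tractable. The best bounds are $2^{k\operatorname{polylog} k}n^{O(1)}$, due to Grohe, Neuen, Schweitzer and Wiebking [10], and $n^{\operatorname{polylog} k}$, due to Wiebking [24].

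### New results

All algorithms are deterministic, and all implied constants are absolute. Objects and canonical labelings are defined in Section 2.

**Theorem 1.** A canonical labeling of a hypergraph with $n$ vertices and $m\ge1$ hyperedges can be computed in time $2^{\operatorname{polylog} n}m^{O(1)}$.

**Theorem 2.** A canonical labeling of an object of size $N$ over an $n$-element ground set can be computed in time $2^{\operatorname{polylog} n}N^{O(1)}$. In particular, this holds for sets of labeling cosets.

**Theorem 3.** Isomorphism of $n$-vertex graphs of treewidth at most $k$ can be decided in time $2^{\operatorname{polylog} k}n^{O(1)}$.

Theorem 3 improves both previous treewidth bounds. Replacing the quasipolynomial factor by a polynomial in any of the three theorems would put graph isomorphism in P.

### Method

Kiefer and Neuen [12] study trees built from four operations: refining a coloring, flipping edges to the sparse side, splitting into independent parts, and individualizing. Only individualizations count towards the depth. When no free operation applies, the structure is regular enough that individualizing makes substantial progress.

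Our recursion uses loosely analogous operations on families of hyperedges.

- We *refine* by counting pairs of hyperedges that agree on a few blocks of vertices.
- We *individualize* a set of blocks only if the resulting subproblems have at most half the active vertices or at most $m^{3/4}$ hyperedges.
- If neither is possible, Lemma 6 shows that the hyperedges fall into well-separated clusters, and we *split* along them.
- A single cluster becomes sparse when we *flip* it at its majority set.

Only $\log^2 n$ steps on any branch are charged to the depth. The other steps either have additive cost or are paid for by the decrease in $m$.

We also use Luks's group reductions [17], the object framework of Schweitzer and Wiebking [22], and Wiebking's technique of canonizing the parts of a partition before merging them [24]. The rank argument in Lemma 6 is modelled on the Ray-Chaudhuri–Wilson bound for designs [21]. The cited group theory depends on the classification of finite simple groups.

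## 2. Preliminaries

Logarithms are binary, and maps compose from left to right. Let $|V|=n\ge2$, and put
$$L=\lceil\log n\rceil+9,\qquad q=2^{L^5}.$$
Groups are given by generators, and we use the standard permutation group algorithms [23]. If $P$ is $G$-invariant, then $G^P$ is the group induced on $P$ and $G_{(P)}$ is the pointwise stabilizer.

### Objects and tags

A *labeling coset* is a set $\Lambda=G\lambda$, where $G\le\operatorname{Sym}(V)$ and $\lambda:V\to[n]$ is a bijection. *Objects* over $V$ are built from vertices, labeling cosets and natural numbers by forming finite sets and tuples. The size of an object is $n$ plus the length of its encoding.

A bijection $g:V\to V'$ acts on objects in the natural way. It fixes numbers, and $\Lambda^g=g^{-1}\Lambda$. Thus $\operatorname{Aut}(G\lambda)=G$. A construction is *equivariant* if it commutes with all such bijections.

A *canonical labeling* is an equivariant assignment $X\mapsto\operatorname{CL}(X)$ of labeling cosets such that $\operatorname{Aut}(\operatorname{CL}(X))=\operatorname{Aut}(X)$. The *canonical form* of $X$ is $X^\lambda$ for any $\lambda\in\operatorname{CL}(X)$. Objects over $[n]$ can be compared in a fixed linear order in polynomial time. Subgroups of $S_n$ have canonical generating sets, also computable in polynomial time [22].

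We say that $Y$ *represents* $X$ if $Y$ is computed equivariantly from $X$ and $\operatorname{Aut}(Y)\le\operatorname{Aut}(X)$. The two groups are then equal, so $\operatorname{CL}(Y)$ is a canonical labeling of $X$.

A *tag* is a pair consisting of a number and a labeling coset. Suppose that $X_1,\dots,X_p$ have been canonized by the same procedure. Define $\operatorname{tag}(X_i)=(c_i,\operatorname{CL}(X_i))$, where $c_i$ is the rank of the canonical form of $X_i$ among the distinct forms in this list. The definitions give the replacement principle of [22]:
$$X_i^g=X_j\iff \operatorname{tag}(X_i)^g=\operatorname{tag}(X_j).\tag{R}$$

### Cited results

**Fact A** (Babai [3], Wiebking [24]). Objects of size $N$ can be canonized in time $2^{\operatorname{polylog} N}$.

Before applying Fact A, we replace the numbers in an object by their ranks among those numbers. The resulting object represents the original one, so the lengths of numbers do not matter.

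**Fact B** (Cameron [5], Maróti [19]; algorithm by Babai, Luks and Seress [4]). Let $G$ be primitive, of degree at most $n$ and order greater than $q$. Then its domain can be identified in polynomial time with $\binom{[k]}s^{e}$, so that
$$A_k^e\le G\le S_k\wr S_e$$
in the product action. Here $2L^2\le k\le n$, $1\le s\le k/2$ and $1\le e\le L$.

The lower bound on $k$ holds because otherwise $|G|\le(ke)^{ke}\le q$. Note also that $2^e e!\le q$ and $n^L\le q$.

**Fact C** (Gottlieb [8]). For $r\le j\le k-r$, the inclusion matrix of $r$-subsets versus $j$-subsets of $[k]$ has rank $\binom kr$ over $\mathbb Q$.

### Merging over small subsets

**Lemma 4.** Let $\mathcal B$ be a family of at most $n$ subsets of $V$, and let $\mathcal I=\{I\subseteq\mathcal B:|I|\le t\}$. Suppose each $I\in\mathcal I$ carries a number or tag $\sigma(I)$. For any labeling coset $\Lambda$, the object
$$(\Lambda,\sigma):=(\Lambda,\{(I,\sigma(I)):I\in\mathcal I\})$$
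can be canonized in time $2^{\operatorname{polylog} n}|\mathcal I|^{O(1)}$.

*Proof.* In order of decreasing $|I|$, form
$$Y_I=\bigl(\Lambda,I,\sigma(I),\{\operatorname{tag}(Y_J):I\subset J\in\mathcal I,\ |J|=|I|+1\}\bigr).$$
Each $Y_I$ has size polynomial in $n$. Canonize it by Fact A, and assign tags jointly on each level.

By (R) and downward induction, if $Y_I^g=Y_{I'}$, then $g$ preserves $\Lambda$ and maps $(J,\sigma(J))$ to $(J^g,\sigma(J^g))$ for every $J\in\mathcal I$ containing $I$. Hence $Y_\emptyset$ represents $(\Lambda,\sigma)$. ∎

## 3. Hypergraphs

### 3.1 The cluster lemma

Let $F$ be a family of $m>n^4$ subsets of a set $W\subseteq V$. Let $\mathcal B$ be a family of $k$ subsets of $W$ that covers $W$, where $5\le k\le n$.

For $x,y\subseteq W$, put
$$D(x,y)=\{B\in\mathcal B:x\cap B\ne y\cap B\}.$$
Then $|D(x,y)|$ is a metric on the subsets of $W$.

Let $r$ be the least positive integer with $r\le k/5$ and $\binom kr>m^2$, and put $t=2r$. If there is no such $r$, put $t=k$. Let $\mathcal I=\{I\subseteq\mathcal B:|I|\le t\}$.

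**Lemma 5.** $|\mathcal I|\le m^6$.

*Proof.* Suppose $r$ exists. By minimality, there are at most $rm^2+km^2\le m^3$ subsets of $\mathcal B$ of size at most $r$. Every member of $\mathcal I$ is a union of two of these.

Otherwise, put $j=\lfloor k/5\rfloor$. Then $m^2\ge\binom kj\ge5^j$, so $2^k\le16\cdot32^j\le16m^5\le m^6$. ∎

For $I\in\mathcal I$, let $W_I=\bigcup I$. The *$I$-classes* are the fibres of the map $x\mapsto x\cap W_I$ on $F$. Define
$$a(I)=|\{(x,y)\in F^2:x\cap W_I=y\cap W_I\}|.$$
An $I$-class is *useful* if either

- $|I|=1$ and the class has size at most $m^{3/4}$, or
- $|I|\ge2$ and the class has size in $[m^{1/4},m^{3/4}]$.

For a nonempty $K\subseteq F$, its *centre* $c(K)$ is the set of vertices lying in more than half of the members of $K$.

**Lemma 6.** Suppose that $a(I)$ depends only on $|I|$ for $I\in\mathcal I$, and that there is no useful class. Then $r$ exists, and the following hold.

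1. The relation $|D(x,y)|<r$ is an equivalence relation on $F$. Call its classes *clusters*.
2. Some cluster has at least two members.
3. If $x$ lies in the cluster $K$, then $|D(x,c(K))|<2r$. Distinct clusters have distinct centres.
4. If $F$ is a single cluster, the map $x\mapsto D(x,c(F))$ is not constant.

*Proof.* We first show:

$(*)$ For no $I\in\mathcal I$ are all $I$-classes singletons.

Suppose $I=\{B_1,\dots,B_j\}$ is a counterexample, and put $I_i=\{B_1,\dots,B_i\}$. Call a class *large* if it has more than $m^{3/4}$ members. Any partition of $F$ has fewer than $m^{1/4}$ large classes. All $\{B_i\}$-classes are large, since none is useful.

For $x\in F$, let $i$ be the first index at which the $I_i$-class of $x$ is not large. Then $i\ge2$. This class is not useful, so it has fewer than $m^{1/4}$ members. It is the intersection of a large $I_{i-1}$-class with a large $\{B_i\}$-class. Each $i$ therefore accounts for fewer than $m^{3/4}$ members of $F$. This gives $m<nm^{3/4}$, contrary to $m>n^4$, and proves $(*)$.

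Since $\mathcal B$ covers $W$, statement $(*)$ implies $\mathcal B\notin\mathcal I$. So $r$ exists and $t=2r$.

Next we show that for all $x,y\in F$,
$$|D(x,y)|<r\quad\text{or}\quad|D(x,y)|>k-r.\tag{1}$$
Let $z(x,y)\in\{0,1\}^{\mathcal B}$ be the indicator vector of $\mathcal B\setminus D(x,y)$. Since $\binom kr>m^2$, some nonzero homogeneous multilinear polynomial $f$ of degree $r$ over $\mathbb Q$ vanishes at all these vectors.

For any polynomial $h$ of degree at most $r$, consider
$$\sum_{x,y\in F}h(z(x,y))^2.$$
This sum is obtained from the multilinear reduction of $h^2$ by replacing each monomial $\prod_{B\in I}z_B$ with $a(I)$. By hypothesis, it is unchanged when the variables of $h$ are permuted.

Consequently, every permuted copy of $f$ vanishes at every $z(x,y)$. So $f$ vanishes at every $0/1$ vector having the same weight as some $z(x,y)$. By Fact C, no such weight lies in $[r,k-r]$. This proves (1).

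*Part 1* follows from (1), the triangle inequality, and $2r\le k-r$.

*Part 2.* If all clusters are singletons, then by (1) distinct members of $F$ agree on fewer than $r$ members of $\mathcal B$. Any $I$ of size $r$ then contradicts $(*)$.

*Part 3.* If $B\in D(x,c(K))$, then $x$ differs from $c(K)$ at some vertex of $B$. At that vertex, $x$ differs from at least half of the members of $K$. Hence
$$\tfrac12|K|\,|D(x,c(K))|\le\sum_{y\in K}|D(x,y)|<r|K|.$$
If two clusters have the same centre, their members are at distance less than $4r\le k-r$. By (1), the clusters coincide.

*Part 4.* Suppose that $D(x,c(F))=J$ for all $x$. By Part 3 there is some $B\in\mathcal B\setminus J$, and $a(\{B\})=m^2$. By hypothesis, the same equality holds for every $B\in\mathcal B$. Then all members of $F$ are equal, a contradiction. ∎

### 3.2 The algorithm

An *instance* $(\Lambda,W,F,\tau)$ consists of

- a labeling coset $\Lambda$, with group $G$;
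- a $G$-invariant *window* $W\subseteq V$;
- a family $F$ of $m\ge1$ subsets of $W$;
- a tag $\tau(x)$ for each $x\in F$.

**Proposition 7.** Instances can be canonized in time $2^{\operatorname{polylog} n}m^{O(1)}$.

Theorem 1 is the case in which $W=V$, the coset $\Lambda$ contains all labelings, and every tag is $(0,\Lambda)$.

For $K\subseteq F$, the *subinstance on $K$* is $(\Lambda,W,K,\tau|_K)$. When a step canonizes several subinstances, their tags are assigned jointly.

The algorithm sometimes chooses a $G$-invariant structure, such as an orbit, a chain of partitions or a normal subgroup. It makes the choice deterministically for $(\lambda^{-1}G\lambda,W^\lambda)$, using canonical generators, and pulls the result back along $\lambda\in\Lambda$. Neither this pair nor the pullback depends on $\lambda$, so the choice is equivariant.

Perform the first applicable step.

**Step 0 (small family).** If $m\le n^4$, apply Fact A.

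**Step 1 (split the window).** If $G$ is intransitive on $W$, choose an orbit $O\subset W$. For each trace $y\in\{x\cap O:x\in F\}$, recursively canonize
$$(\Lambda,\ W\setminus O,\ \{x\setminus O:x\in F,\ x\cap O=y\}),$$
with tags inherited from $F$. Give $y$ the tag of this instance. Then recursively canonize the family of tagged traces, with coset $\Lambda$ and window $O$, and return the result.

From now on, $G$ is transitive on $W$. Choose a longest strictly refining chain of $G$-invariant partitions
$$\{W\}=\mathcal P_0,\ \mathcal P_1,\ \dots,\ \mathcal P_\ell,$$
and write $\ell=\ell(G,W)$. We have $1\le\ell\le\log n$, and $G$ acts primitively on $\mathcal P_1$.

Such a chain can be found in time $n^{O(\log n)}$. Indeed, every block is the smallest block containing some set of at most $1+\log n$ points, so all blocks through a given point can be listed.

If $|G^{\mathcal P_1}|>q$, apply Fact B to obtain $k,s,e$.

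**Step 2 (branch over cosets).** This step applies in two cases.

- If $|G^{\mathcal P_1}|\le q$, let $H$ be the kernel of the action on $\mathcal P_1$.
- If $|G^{\mathcal P_1}|>q$ and $e\ge2$, let $H$ be the preimage of $G^{\mathcal P_1}\cap S_k^e$.

In both cases, $H$ is normal and has index at most $q$. Recursively canonize $(H\lambda,W,F,\tau)$ for each coset $H\lambda\subseteq\Lambda$. Canonize the set of resulting tags by Fact A, and return the result.

In the remaining case $e=1$, so the parts of $\mathcal P_1$ are indexed by $\binom{[k]}s$. Let $B_i$ be the union of the parts whose index contains $i$, and put $\mathcal B=\{B_1,\dots,B_k\}$. This family covers $W$, each of its members has size at most $|W|/2$, and $G$ induces $A_k$ or $S_k$ on it. We use the notation of Section 3.1.

**Step 3 (refine).** If $a(I)$ does not depend only on $|I|$, compute $\Lambda'=\operatorname{CL}(\Lambda,a)$ by Lemma 4. Recursively canonize $(\Lambda',W,F,\tau)$ and return the result. The group of $\Lambda'$ is a proper subgroup of $G$, because $G$ is transitive on the subsets of $\mathcal B$ of each size.

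**Step 4 (split the family).** Let $F^*$ be the union of all useful classes, over all $I\in\mathcal I$. If $\emptyset\ne F^*\ne F$, recursively canonize the subinstances on $F^*$ and $F\setminus F^*$. Canonize the pair of their tags by Fact A, and return the result.

**Step 5 (individualize).** If $F^*=F$, recursively canonize the subinstance on every useful class.

For each $I$ that has a useful class, form the *quotient instance* $Q_I$ as follows.

- Its coset is $\operatorname{CL}(\Lambda,I)$, computed by Fact A.
- Its window is $W_I$.
- Its members are the traces on $W_I$ of the useful $I$-classes. Each trace carries the tag of the subinstance on its class.

Recursively canonize all the $Q_I$, and put $\sigma(I)=\operatorname{tag}(Q_I)$. For all other $I$, put $\sigma(I)=0$. Return $\operatorname{CL}(\Lambda,\sigma)$, computed by Lemma 4.

If none of these steps applies, the hypotheses of Lemma 6 hold.

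**Step 6 (split into clusters).** If there are at least two clusters, recursively canonize the subinstance on each cluster $K$, and attach its tag to $c(K)$. Recursively canonize the family of tagged centres, with coset $\Lambda$ and window $W$, and return the result.

**Step 7 (flip).** Now $F$ is a single cluster. The flipped set $x\mathbin\triangle c(F)$ meets exactly the members of $D(x,c(F))$, and $D(x,c(F))\in\mathcal I$. Recursively canonize the subinstance on each nonempty fibre
$$\{x\in F:D(x,c(F))=I\},$$
and let $\sigma(I)$ be its tag. Put $\sigma(I)=0$ for empty fibres. Return $\operatorname{CL}(\Lambda,\sigma)$, computed by Lemma 4.

### 3.3 Correctness

Termination is proved below. Every construction is equivariant. By induction, it suffices to check that each automorphism $g$ of the last object canonized in a step preserves the input instance.

- In Step 1, $g\in G$, and by (R) it maps the instance over each trace $y$ to the instance over $y^g$. So it preserves the tagged family $F$.
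- In Step 2, $g$ permutes the child instances by (R). It therefore preserves $(W,F,\tau)$ and the union $\Lambda$ of their cosets.
- In Step 3, $g$ preserves $(W,F,\tau)$ and lies in $\operatorname{Aut}(\Lambda')\le G$.
- In Steps 4–7, (R) shows that $g$ permutes a collection of subinstances whose families cover $F$. In Step 5, apply (R) first to the $Q_I$ and then to the tags of their members. Hence $g$ preserves the input.

### 3.4 Depth and running time

Consider the recursion tree. Along any downward path, groups and windows decrease under inclusion, and $m$ does not increase.

Call an edge *charged* if it comes from Step 2, or if it leads from Step 5 to a quotient $Q_I$ with $|I|=1$.

**Lemma 8.** Every downward path has at most $\log^2 n$ charged edges.

*Proof.* Take two charged edges on a path. Let $(G,W)$ and $(G',W')$ be the groups and windows at their upper ends, in this order. Both actions are transitive. We claim that
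$$|W'|\le|W|/2\quad\text{or}\quad\ell(G',W')>\ell(G,W).$$

If the first edge comes from Step 5, then $W'$ lies in a member of $\mathcal B$. If it comes from the first case of Step 2, then $G'\le H$, so $W'$ lies in a part of $\mathcal P_1$. In both cases $|W'|\le|W|/2$.

In the second case of Step 2, $H$ also preserves the partition of $W$ by the first coordinate of $\binom{[k]}s^e$. This partition lies strictly between $\mathcal P_0$ and $\mathcal P_1$. So $G'\le H$ preserves a chain of length $\ell(G,W)+1$ in which each step splits every part into at least two equal parts.

If two consecutive partitions of this chain have the same restriction to $W'$, then $W'$ contains at most half of each part of the coarser one, so $|W'|\le|W|/2$. Otherwise the restricted chain is strict, and $\ell(G',W')>\ell(G,W)$. This proves the claim.

Thus each of the at most $\log n$ values of $\lfloor\log|W|\rfloor\ge1$ occurs at no more than $\log n$ charged edges of the path. ∎

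Every uncharged edge strictly decreases $W$ (Step 1), $G$ (Step 3) or $m$ (Steps 4–7). For Steps 6 and 7, this uses Parts 2 and 4 of Lemma 6. Subgroup chains in $S_n$ have length at most $\log n!$, so the tree has height at most $m+n^{O(1)}$.

Call an inner node *final* if all its children are leaves. For a node $u$ whose family has size $m$, let $T(u)$ count the final nodes in its subtree. Let $d$ be the largest number of charged edges on a downward path from $u$. We prove by induction that
$$T(u)\le(2q)^d(m-1)^{40}.\tag{2}$$
This is clear for leaves and final nodes. At any other node, $T(u)$ is the sum of the values at its children. Let $m_j$ be the sizes of their families.

*Steps 1, 3, 4, 6 and 7.* The children correspond to the $p$ parts of a partition of $F$, together with at most one further instance of size $p$. Thus
$$\sum_j(m_j-1)\le(m-p)+(p-1)=m-1,$$
which gives (2).

*Step 2.* There are at most $q$ children, all reached by charged edges. This gives (2).

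*Step 5.* At most $n\le q$ children are reached by charged edges. They contribute at most half of the right side of (2). By Lemma 5, there are at most $m^6(m+1)\le m^8$ other children.

Each of these has size at most $m^{3/4}$. For useful classes this holds by definition. For $Q_I$ with $|I|\ge2$, it holds because useful $I$-classes have at least $m^{1/4}$ members. These children therefore contribute at most
$$(2q)^d m^8m^{30}\le\tfrac12(2q)^d(m-1)^{40},$$
using $m>n^4\ge16$. This proves (2).

Every inner node lies on a path from the root to a final node, and has at most $q+m^8$ children. By (2), Lemma 8 and the height bound, the tree has $2^{\operatorname{polylog} n}m^{O(1)}$ nodes. By Fact A and Lemmas 4 and 5, the work at each node satisfies a bound of the same form. This proves Proposition 7 and Theorem 1. ∎

## 4. Multiple cosets and general objects

We reduce sets of cosets to tagged hypergraphs on quasipolynomially many vertices.

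### 4.1 A subgroup lemma

For groups $K<G$, a *witness* for $(G,K)$ is a subgroup $H\le G$ with $HK\ne G$. Equivalently, $K$ is intransitive on the right cosets of $H$.

**Proposition 9.** Given $K<G\le S_n$, one can compute a witness of index $2^{\operatorname{polylog} n}$ in time $2^{\operatorname{polylog} n}$.

The proof uses three further cited results.

**Fact D.**

1. A $6$-transitive subgroup of $S_k$ contains $A_k$ [5].
2. Let $k\ge10$ and $1\le j\le k/4$. Every subgroup of $A_k$ of index less than $\binom kj$ contains $\operatorname{Alt}([k]\setminus S)$ for some $S$ with $|S|<j$ [6, Theorem 5.2A].
3. (Babai's Unaffected Stabilizers Theorem [1].) Let $K$ have degree at most $n$. Let $\psi:K\to\operatorname{Sym}(T)$ be a homomorphism whose image contains $\operatorname{Alt}(T)$, where $|T|>\max(8,2+\log n)$. Call a point $v$ *unaffected* if $\psi(K_v)\ge\operatorname{Alt}(T)$. Then the image of the pointwise stabilizer of all unaffected points contains $\operatorname{Alt}(T)$.

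*Proof of Proposition 9.* Witnesses lift in two ways.

- If $G_1\le G$, a witness $H$ for $(G_1,K\cap G_1)$ is a witness for $(G,K)$, since $HK\cap G_1=H(K\cap G_1)$.
- If $P$ is $G$-invariant, the preimage of a witness for $(G^P,K^P)$ is a witness for $(G,K)$ of the same index.

Let $\Omega$ be the domain. A *frame* is a $G$-invariant set $C\subseteq\Omega$ with $K^C=G^C$. Its *width* is the largest size of a $G$-orbit outside $C$. The empty set is a frame of width at most $n$.

Given a frame of width at most $w$, we construct a witness of index at most $q^{3+2\log w}$. We either find a witness of index at most $q^3$ directly, or make one recursive call of width at most $w/2$ and lose a factor of at most $q^2$ in the index.

*Normalization.* Add orbits to $C$ one at a time while it remains a frame. Since $K<G$, some orbit $A$ cannot be added. Then $2\le|A|\le w$. Restricting both groups to $C\cup A$, we may assume that $\Omega=C\cup A$.

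*Descent.* Let $G_1\le G$ have index at most $q$, and put $K_1=K\cap G_1$. We either obtain a witness of index at most $q^2$, or all of the following hold:

- (a) $G_1K=G$, and hence $K_1<G_1$;
- (b) $K_1^C=G_1^C$;
- (c) $K_1$ and $G_1$ have the same orbits.

If (a) fails, $G_1$ is a witness. If (b) fails, take the preimage of $K_1^C$ in $G_1$. It is a proper subgroup containing $K_1$, and thus a witness. Its index in $G_1$ is
$$|G_1^C:K_1^C|\le|K^C:K_1^C|\le|K:K_1|\le q.$$
If (c) fails, a suitable point stabilizer in $G_1$ is a witness.

To *descend to $G_1$* means to perform these tests and stop if a witness is found.

Choose a block system of $A$ with at least two blocks on which $G$ acts primitively. If the induced group has order at most $q$, descend to the kernel. There $C$ is a frame of width at most $|A|/2$, and we recurse.

Otherwise apply Fact B. Descend to the preimage $G_1$ of $A_k^e$, and rename $(G_1,K_1)$ as $(G,K)$. Projection to the first factor gives an epimorphism $\varphi:G\to A_k$. Its kernel $G_0$ fixes the first coordinate of every block, so its orbits on $A$ have size at most $|A|/2$.

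If $\varphi(K)\ne A_k$, then by Fact D(1) the preimage of the pointwise stabilizer of six points is a witness, of index at most $n^6\le q$. So assume that $\varphi(K)=A_k$.

For an $L$-subset $T\subseteq[k]$, let $G_T$ be the preimage of its setwise stabilizer, and put $K_T=K\cap G_T$. The induced map $\psi:K_T\to\operatorname{Sym}(T)$ has image containing $\operatorname{Alt}(T)$.

For $v\in A$, the group $\varphi(K_v)$ has index at most $n<\binom kL$ in $A_k$. By Fact D(2), it contains $\operatorname{Alt}([k]\setminus S_v)$ for some $S_v$ with $|S_v|<L$. If $T\cap S_v=\emptyset$, then $v$ is unaffected by $\psi$. A random $T$ meets $S_v$ with probability at most $L^2/k\le1/2$.

By trying all $T$, we can therefore find one for which at most half of $A$ is affected. Descend to $G_T$, which has index at most $n^L\le q$. Put
$$P=C\cup\{v\in A:v\text{ is affected}\}.$$
This set is $K_T$-invariant, and hence $G_T$-invariant by (c).

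*Case 1: $K_T^P\ne G_T^P$.* By (b), $C$ is a frame for this pair, of width at most $|A|/2$. Recurse and lift the witness.

*Case 2: $K_T^P=G_T^P$.* Let $N_T$ be the pointwise stabilizer of $\Omega\setminus P$ in $K_T$. By Fact D(3), $\varphi(N_T)\ne1$.

Every $g\in G_T$ agrees on $P$ with some $g'\in K_T$. Since $N_T$ is supported on $P$, conjugation by $g$ and by $g'$ agree on $N_T$. So $G_T$ normalizes $N_T$. Because $G=G_TK$, the normal closure $N$ of $N_T$ in $G$ lies in $K$. Simplicity of $A_k$ gives $\varphi(N)=A_k$, so
$$G=G_0N,\qquad N\le K,\qquad N\trianglelefteq G.$$
In particular, $K_0=K\cap G_0$ is a proper subgroup of $G_0$.

We claim that $C$ is a frame for $(G_0,K_0)$. Put $M=G_{(C)}$. Then $M\trianglelefteq G$ and $G=KM$.

If $M\le G_0$, we have $G=K(M\cap G_0)$. Otherwise $\varphi(M)=A_k$. Then $[M,N]\le M\cap K$ maps onto $A_k$, so $M=(M\cap K)(M\cap G_0)$. Again $G=K(M\cap G_0)$. Intersecting with $G_0$ gives $G_0=K_0(M\cap G_0)$, which proves the claim.

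This frame has width at most $|A|/2$. Recursively find a witness $H$ for $(G_0,K_0)$, and return the subgroup $HN$. It satisfies
$$HNK=HK\ne G,\qquad |G:HN|\le|G_0:H|.$$

There are at most $\log n$ recursive calls. Each computes kernels, pointwise stabilizers, normal closures, and subgroups of index at most $q^{O(1)}$ with efficient membership tests. Each therefore takes time $q^{O(1)}$. ∎

### 4.2 Proof of Theorem 2

We first canonize pairs $(\Lambda,J)$, where $J$ is a set of tags and $\Lambda$ has group $G$. If $|J|\le1$, use Fact A.

Otherwise, compute the canonical form of $(\Lambda,x)$ for each $x\in J$ by Fact A. If these forms differ, split $J$ into the elements of least form and the rest. Recurse on both parts, and canonize the pair of resulting tags by Fact A.

We may now assume that $J$ lies in one $G$-orbit. Since $|J|\ge2$, the stabilizer $G_x$ is a proper subgroup of $G$ for each $x\in J$.

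Let $(\bar\Lambda,\bar x)$ be the common canonical form. Put $\bar G=\operatorname{Aut}(\bar\Lambda)$ and $\bar K=\operatorname{Aut}(\bar\Lambda,\bar x)$. Apply Proposition 9 to canonical generators of these groups, obtaining a witness $\bar H$. Let $\bar\lambda$ be the lexicographically least element of $\bar\Lambda$.

Transport the $\bar G$-orbit of the coset $\bar H\bar\lambda$ to $V$ by a bijection taking $\bar\Lambda$ to $\Lambda$. The resulting family $\mathcal U$ of subcosets of $\Lambda$ does not depend on this bijection, so it is equivariant. It has size $2^{\operatorname{polylog} n}$. The group $G$ is transitive on $\mathcal U$, whereas each $G_x$ with $x\in J$ is intransitive.

Using Fact A, let $f_x(U)$ be the rank of the canonical form of $(U,x)$ among the forms of all pairs in $\mathcal U\times J$. At most $|\mathcal U|$ ranks occur, because $J$ lies in one $G$-orbit. Any isomorphism from $(U,x)$ to $(U',x)$ belongs to $G_x$. Hence each function $f_x$ is nonconstant.

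*If all $f_x$ equal one function $f$,* replace $\Lambda$ by $\operatorname{CL}(\Lambda,f)$, computed by Fact A, and recurse. The new pair represents the old one. Its group is strictly smaller, since $f$ is nonconstant and $G$ is transitive on $\mathcal U$.

*Otherwise,* recursively canonize $(\Lambda,J_f)$ for each nonempty fibre $J_f=\{x\in J:f_x=f\}$, and attach its tag to $f$. By (R), the coset $\Lambda$ together with the tagged functions represents $(\Lambda,J)$.

To canonize this object, identify each $f$ with its graph, which is a subset of
$$V^+=V\sqcup(\mathcal U\times[|\mathcal U|]).$$
Every $g\in G$ extends naturally to a permutation $g^+$ of $V^+$. Extend each labeling $\lambda$ of $V$ to a labeling $\lambda^+$ by listing the new points $(U,i)$ in the order of $(U^\lambda,i)$. Then $(g\lambda)^+=g^+\lambda^+$. So $\Lambda$ and the cosets in the attached tags, whose groups lie in $G$, extend equivariantly to labeling cosets of $V^+$.

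Apply Proposition 7 with window $V^+$. The orders that the resulting labelings induce on $V$ form the required canonical labeling. Since $|V^+|\le2^{\operatorname{polylog} n}$, this takes time $2^{\operatorname{polylog} n}|J|^{O(1)}$.

Each recursive step either partitions $J$ into at least two parts, or keeps $J$ and strictly decreases $G$. There are thus $O(|J|n\log n)$ calls. Starting with the coset of all labelings, we canonize any set of tags within the required time.

Finally, canonize a general object from the bottom up. Fact A handles vertices, numbers and cosets. By (R), a set is represented by the set of tags of its members. A tuple is represented in the same way, with each position encoded in the number of the corresponding tag. ∎

## 5. Graphs of treewidth $k$

We follow the decomposition strategy of [16, 10], whose invariant bags have size $2^{O(k\log k)}$. To apply Theorem 2, we need much smaller bags. We obtain bags of size $O(k^6)$ by rounding a canonical fractional separator, in the spirit of Leighton and Rao [14].

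We assume that $k$ is given. Otherwise, the polynomial-time approximation of [7] supplies an upper bound polynomial in the treewidth, which suffices. Put
$$\kappa=k+1,\qquad s_0=512\kappa^2,\qquad s_1=s_0+ks_0^2.$$
For a connected vertex set $Z$, let $\partial Z$ be its set of neighbours outside $Z$. A set $B$ *splits* $Z$ if $\partial Z\subsetneq B\subseteq Z\cup\partial Z$.

Among the minimum separators between two vertex sets, there is a unique one closest to the first set. It can be computed by maximum flow. We call it *leftmost*.

### 5.1 Invariant bags of polynomial size

**Lemma 10.** Let $\Delta$ be a graph of treewidth at most $k$ in which any two nonadjacent vertices are separated by at most $k$ other vertices. Let $Z$ be connected, and suppose that $S=\partial Z$ is not a clique and $|S|\le s_1$.

One can compute, equivariantly and in polynomial time, a set $B$ splitting $Z$ such that $|B|\le9\kappa s_1$ and every component $Z'$ of $Z\setminus B$ satisfies $|\partial Z'|\le s_1$.

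*Proof.* Replace $\Delta$ by $\Delta[Z\cup S]$, and put $s=|S|$. Any two vertices of $S$ are joined by a path with interior in $Z$.

Suppose first that $s\le s_0$. For each ordered pair of distinct nonadjacent vertices $x,y\in S$, take the leftmost minimum separator avoiding $x$ and $y$. It has size at most $k$ and meets $Z$. Let $B$ be the union of $S$ and these separators. Then $|B|\le s_1$, and we are done.

Now let $s>s_0$. Consider variables $w_v,\delta_{xv}\in[0,1]$, for $x\in S$ and $v\in V(\Delta)$, subject to
$$\sum_vw_v\le\kappa,\qquad \delta_{xx}\le w_x,\qquad \sum_{y\in S}\delta_{xy}\ge s/2,$$
$$\delta_{xv}\le\delta_{xu}+w_v\quad\text{for all adjacent }u,v.$$
Let $d(x,v)$ be the minimum $w$-weight of an $x$–$v$ path, counting both ends. The constraints imply $\delta_{xv}\le d(x,v)$.

The system is feasible. By the treewidth bound, one can delete at most $\kappa$ vertices so that every component contains at most $s/2$ vertices of $S$. Take $w$ to be the indicator of the deleted set, and put $\delta_{xv}=\min(1,d(x,v))$.

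Compute the feasible point of least Euclidean norm. It is unique, and hence equivariant. Convex quadratic programming finds it exactly in polynomial time [13].

For $x\in S$, define
$$L_x=\{y\in S:d(x,y)\le1/8\},\qquad R_x=\{y\in S:d(x,y)\ge1/4\}.$$
We have $s/2\le|R_x|+s/4$, so $|R_x|\ge s/4>8\kappa$. Every $L_x$–$R_x$ path has weight at least $1/8$. By Menger's theorem, these sets have a separator of size at most $8\kappa$. Here separators may contain vertices of $L_x\cup R_x$.

*Case 1: $|L_x|>8\kappa$ for some $x$.* For each such $x$, let $Q_x$ be the leftmost minimum $L_x$–$R_x$ separator. It contains neither all of $L_x$ nor all of $R_x$, so it meets $Z$. Put $B=S\cup\bigcup_xQ_x$. Then $B$ splits $Z$, and $|B|\le9\kappa s$.

We bound the boundaries by a version of the uncrossing argument in [16]. Let $Z_1\subseteq Z$ be connected, and let $Z_2$ be a component of $Z_1\setminus Q_x$. We claim that $|\partial Z_2|\le|\partial Z_1|$.

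The component of $\Delta-Q_x$ containing $Z_2$ misses $L_x$ or $R_x$; say it misses $L_x$. Take $|Q_x|$ disjoint $L_x$–$R_x$ paths, each meeting $Q_x$ exactly once. From each $v\in Q_x\cap Z_1$, follow its path towards $L_x$ to the first vertex $v'$ outside $Z_1$.

The vertices $v'$ are distinct and lie in $\partial Z_1$. They are connected to $L_x$ in $\Delta-Q_x$, so none lies in $\partial Z_2$. Since $\partial Z_2\subseteq\partial Z_1\cup(Q_x\cap Z_1)$, the claim follows. Removing the sets $Q_x$ one at a time gives $|\partial Z'|\le s$.

*Case 2: $|L_x|\le8\kappa$ for all $x$.* Let $Q=\{v:w_v\ge1/32\}$, so that $|Q|\le32\kappa$. We claim that each component $D$ of $\Delta-Q$ contains at most $s/2$ vertices of $S$.

Suppose otherwise. If $w(D)\le1/8$, then $L_x\supseteq S\cap D$ for $x\in S\cap D$, a contradiction. So $w(D)>1/8$. By adding vertices one at a time, extend each $x\in S\cap D$ to a connected set $D_x\subseteq D$ of weight in $[1/32,1/16)$.

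The sum of these weights exceeds $s/64$. Hence some vertex lies in more than $s/(64\kappa)>8\kappa$ of the sets $D_x$. The corresponding vertices $x$ have pairwise distance at most $1/8$, again a contradiction. This proves the claim.

Put $B=S\cup Q$. If $Q$ missed $Z$, the connected set $Z\cup(S\setminus Q)$ would contain at least $s-32\kappa>s/2$ vertices of $S$. So $B$ splits $Z$. Finally, $|B|\le s+32\kappa$, and each component $Z'$ satisfies $|\partial Z'|\le32\kappa+s/2\le s$. ∎

### 5.2 An invariant family of bags

It suffices to treat a connected input graph $\Gamma$. We use two cited constructions, both equivariant and computable in polynomial time; see [10, Section 3].

- Join every nonadjacent pair connected by more than $k$ internally disjoint paths. The resulting graph $\Gamma^+$ has treewidth at most $k$, and any two nonadjacent vertices in it are separated by at most $k$ other vertices [16].
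- The graph $\Gamma^+$ has a tree decomposition with $O(n)$ nodes whose adhesion sets are cliques and whose bags induce connected graphs without clique separators. This is due to Leimer [15], with the invariant version due to Elberfeld and Schweitzer. Call these bags *atoms*.

Components and boundaries now refer to $\Gamma^+$. Given a family $\mathcal F$ of vertex sets, recursively call a connected set $Z$ *good* if some $B\in\mathcal F$ splits $Z$ and all components of $Z\setminus B$ are good. Call such a pair $(Z,B)$ *valid*.

**Lemma 11.** One can compute, equivariantly and in polynomial time, a family $\mathcal F$ of sets of size $O(k^6)$ for which $V(\Gamma)$ is good.

*Proof.* An *entry* is either $V(\Gamma)$ or a component of $\Gamma^+-A_0$ for an atom $A_0$.

Every entry $Z$ has a clique as its boundary and is split by an atom. This is clear for $V(\Gamma)$. Otherwise, the nodes whose bags meet $Z$ form a subtree not containing $A_0$. Let $A$ be its bag closest to $A_0$. The set $\partial Z$ lies in every bag on the path from $A_0$ to $A$, so it is a clique contained in $A$. The set $A\setminus\partial Z$ is connected and meets $Z$, so it lies in $Z$. Thus $A$ splits $Z$.

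For any atom $A$ splitting $Z$, some $v\in A\cap Z$ has at most $k$ neighbours in $A$. To see this, take a tree decomposition of $\Gamma^+[A]$ of width at most $k$, rooted at a bag containing the clique $\partial Z$. Choose $v\notin\partial Z$ whose highest bag is deepest. That bag contains all neighbours of $v$ in $A$.

For every such triple $(Z,A,v)$, let $B_0$ consist of $\partial Z$, the vertex $v$, and the neighbours of $v$ in $A$. Then $|B_0|\le2\kappa$. Apply Lemma 10 in $\Gamma^+[A]$ to each component of $A\setminus B_0$, and recursively to all components that result.

The lemma always applies. The boundary in $A$ of each processed set has size at most $s_1$. It separates that set from $v$, so it is not a clique.

Let $\mathcal F$ contain all the sets $B_0$ and all sets produced by Lemma 10. There are polynomially many triples, and each produces at most $n$ sets. The construction is equivariant.

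We show by induction on $|Z|$ that every entry is good. Fix a triple $(Z,A,v)$. The components of $Z\setminus A$ are smaller entries, so they are good and have clique boundaries.

For a processed set $Y\subseteq A$, let $\widehat Y$ be the union of $Y$ and the components of $Z\setminus A$ adjacent to it. Since those components have clique boundaries, $\partial\widehat Y$ equals the boundary of $Y$ in $A$. So the set $B$ chosen for $Y$ splits $\widehat Y$.

For the same reason, each component of $\widehat Y\setminus B$ is either a component of $Z\setminus A$ or a set $\widehat{Y'}$, where $Y'$ is a component of $Y\setminus B$. By induction on $|Y|$, all sets $\widehat Y$ are good. The same description applies to the components of $Z\setminus B_0$, so $Z$ is good. ∎

### 5.3 Proof of Theorem 3

Apply Lemma 11 to both input graphs. If $B$ splits $Z$, the components of $Z\setminus B$ are components of $\Gamma^+-B$. We therefore need to consider only $V(\Gamma)$ and the components of $\Gamma^+-B$ for $B\in\mathcal F$. There are polynomially many such sets. The good sets and valid pairs among them can be found in order of increasing size.

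In the same order, we compute for each good set $Z$ a tag $\tau(Z)$ over the ground set $\partial Z$. The numbers in these tags are names of canonical forms, taken from one dictionary shared by both graphs. We maintain two properties.

1. If a bijection $\partial Z\to\partial Z'$ maps $\tau(Z)$ to $\tau(Z')$, it extends to an isomorphism between the subgraphs of the input graphs induced on $Z\cup\partial Z$ and $Z'\cup\partial Z'$.
2. Every isomorphism $g$ between the input graphs maps $\tau(Z)$ to $\tau(Z^g)$.

For a valid pair $(Z,B)$, form an object $O(Z,B)$ over $B$. It consists of $\partial Z$, the edge set of $\Gamma[B]$, and the multiset of pairs $(\partial Y,\tau(Y))$ over the components $Y$ of $Z\setminus B$. To regard $\tau(Y)$ as a tag over $B$, extend its labelings in all possible ways.

Canonize $O(Z,B)$ by Theorem 2. Let $\sigma(Z,B)$ consist of the name of its canonical form and the coset of orders that its canonical labelings induce on $\partial Z$. Then use Theorem 2 to canonize
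$$\{\sigma(Z,B):(Z,B)\text{ is valid}\}$$
over $\partial Z$. Let $\tau(Z)$ consist of the name of the resulting form and the canonical labeling. Ground sets of size at most one are handled trivially.

Property 2 follows by induction from equivariance.

For Property 1, suppose $g$ maps $\tau(Z)$ to $\tau(Z')$. By (R), it maps some $\sigma(Z,B)$ to some $\sigma(Z',B')$. So $O(Z,B)$ and $O(Z',B')$ have the same canonical form, and have canonical labelings $\lambda,\lambda'$ whose boundary orders correspond under $g$. Hence $\lambda\lambda'^{-1}$ is an isomorphism of these objects that extends $g$.

This isomorphism matches the components of $Z\setminus B$ with those of $Z'\setminus B'$, respecting boundaries and tags. By induction, it extends over each component. Every edge of $\Gamma[Z\cup\partial Z]$ lies within $B$ or within a component together with its boundary. The extensions therefore combine to the required isomorphism.

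By Properties 1 and 2, the input graphs are isomorphic exactly when their full vertex sets receive the same tag. We applied Theorem 2 polynomially many times, to objects of polynomial size over ground sets of size $O(k^6)$. The total time is $2^{\operatorname{polylog} k}n^{O(1)}$. ∎
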